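\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\def\re{\mathbb{R}}
\def\e{\epsilon}
\def\G{\mathcal{G}}
\def\P{\mathsf{P}}
\def\E{\mathsf{E}}
\def\la{\langle}
\def\ra{\rangle}

\title{On Subgradient Methods with Limited Memory:\\ A Quadratic Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
This paper studies the number $T$ of subgradient evaluations that a deterministic method needs to minimize a Lipschitz convex function of $n$ variables to accuracy $\e$, when it can keep only $M$ bits between evaluations. We prove that $TM\ge c\,n^3\ln^2(1/\e)/\ln n$ whenever $\e$ is below a fixed inverse power of $n$. The cutting-plane method attains this product up to the factor $\ln n$. In particular, every deterministic method that stores a constant number of vectors, as mirror descent with averaging does, needs at least of the order $n^2$ evaluations. The best previous lower bound for such methods was of the order $n^{1.6}$. The proof rests on a masking device, which lets a resisting oracle adapt to the past queries without its answers becoming an extra memory for the method.
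\end{abstract}

\section{Introduction}\label{sec:intro}
Much of the appeal of subgradient methods comes from how little they have to remember. The mirror-descent method with weighted averaging of Nedi\'c and Lee~\cite{NL} keeps an iterate, an average and one scalar, and it attains the rate $1/\sqrt{k}$ at every iteration $k$. This rate cannot be improved while $k$ is smaller than the dimension $n$. For larger $k$, cutting-plane methods~\cite{NY,Vaidya} are much faster. They reach accuracy $\e$ after $O(n\ln(1/\e))$ queries, but they store of the order $n$ vectors. Woodworth and Srebro~\cite{WS} asked how the number of queries trades off against memory between these two extremes. They posed the question for deterministic methods, and singled out memory linear in $n$ as the most important case.

The first impossibility result is due to Marsden et al.~\cite{MSSV}, who showed that $n^{1.25-\delta}$ bits force $n^{1+4\delta/3}$ queries, even for randomized methods (we omit logarithmic factors in this review). Blanchard, Zhang and Jaillet~\cite{BZJ1} showed that deterministic methods with $n^{2-\delta}$ bits need $n^{1+\delta/3}$ queries, and they added the dependence on $\ln(1/\e)$ in~\cite{BZJ2}. Chen and Peng~\cite{CP} reached all subquadratic memory sizes for randomized methods. Most recently, Menart, Nikolov and Shamir~\cite{MNS} proved that $M$ bits force $n^2/\sqrt{M}$ queries for randomized methods and $\min\{n^{1.6},n^{8/3}/M^{2/3}\}$ queries for deterministic ones. Stronger bounds are known for the feasibility problem with a separation oracle, namely $n^3/M$ in~\cite{BZJ1} and bounds that grow polynomially with $1/\e$ in~\cite{Blanchard} (see also~\cite{YB}). They do not carry over to minimization, where all the answers have to come from one convex function.

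In this paper, we prove a lower bound of the order $n^3/M$ for convex minimization. Specifically, every deterministic method with $M$ bits and $T$ queries that guarantees accuracy $\e\le n^{-1000}$ satisfies
\[TM\ge c\,\frac{n^3\ln^2(1/\e)}{\ln n}\]
(see Theorem~\ref{thm:main}). For linear memory this raises the exponent of $n$ from $1.6$ to $2$. To the best of our knowledge, it is the first quadratic lower bound for the problem. It improves on~\cite{MNS} for all $M$ below $n^{1.4}$, while for larger subquadratic $M$ their deterministic bound remains the stronger one. Our result also determines the least possible value of the product $TM$ up to a factor $\ln n$.

Several parts of the construction are borrowed. As in~\cite{MSSV}, the objective reveals useful information only near the null space of a random matrix, and a method with little memory has to read many rows again in order to produce many independent null vectors. As in the classical resisting oracle of Nemirovski and Yudin~\cite{NY}, each new subgradient is chosen orthogonal to earlier queries. An adaptive choice of this kind was brought into the memory setting in~\cite{BZJ1}, and the repetition at decreasing scales follows~\cite{NY,BZJ2}. The difficulty in combining these ideas is that an adaptively chosen subgradient depends on the past queries and can be requested again later. The oracle may thus act as a large external memory. The new step is to add to every such subgradient a fresh and much larger random vector from the row space of the matrix. This hardly changes the function near the null space. We prove that it makes the adaptive part useless for finding null vectors, regardless of how that part was chosen.

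Section~\ref{sec:prelim} describes the problem and the class of methods, and it collects two facts about Gaussian matrices. Section~\ref{sec:mask} establishes the masking result. In Section~\ref{sec:lower}, we construct the objective function and derive the lower bound. Section~\ref{sec:con} concludes the paper.

\section{Subgradient Methods with Limited Memory}\label{sec:prelim}
We work with the problem
\begin{equation}\label{eqn:prob}
\hbox{minimize } f(x)\quad\hbox{subject to } x\in X=\{x\in\re^n\mid \|x\|\le1\},
\end{equation}
whose optimal value is denoted by $f^*$. The symbol $\|\cdot\|$ stands for the Euclidean norm of a vector and the spectral norm of a matrix, and $\|\cdot\|_F$ stands for the Frobenius norm. The objective is taken from the class used in~\cite{WS}.

\begin{assumption}\label{asum:f}
The function $f:\re^n\to\re$ is convex and $1$-Lipschitz, and it attains its minimum over $\re^n$ at a point of $X$.
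\end{assumption}

Let $g(x)$ denote a subgradient of $f$ at $x$. Following~\cite{WS}, a deterministic method with $M$ bits and $T$ queries has a state $s_k\in\{0,1\}^M$, starts from $s_1=0$, and evolves by
\begin{equation}\label{eqn:method}
x_k=Q_k(s_k),\qquad s_{k+1}=R_k\big(s_k,f(x_k),g(x_k)\big)\qquad\hbox{for }k=1,\ldots,T.
\end{equation}
Its output is $x_{T+1}=Q_{T+1}(s_{T+1})$, which we treat as one more query. The maps $Q_k$ and $R_k$ are arbitrary Borel maps. Thus, the queries may lie anywhere in $\re^n$, the answers are exact, and the computation between two queries is unrestricted. The method is {\it $\e$-accurate} if $f(x_{T+1})-f^*\le\e$ for every $f$ satisfying Assumption~\ref{asum:f} and every choice of the map $g$.

We will use two known results. An $\e$-accurate method has $M\ge n\ln(1/(2\e))$, by a packing argument~\cite[Appendix~C]{WS}. For polynomially small $\e$, a version of Vaidya's method is $\e$-accurate with $M=O(n^2\ln(1/\e))$ and $T=O(n\ln(1/\e))$~\cite{BZJ2}.

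From now on, $n$ exceeds a large absolute constant and $0<\e\le n^{-1000}$. We set
\[L=\ln(1/\e),\qquad K=\lceil nL\rceil,\qquad m=\lceil 9n/10\rceil,\qquad q=\lfloor n/40\rfloor,\]
\[\tau=\e^{1/21},\qquad \sigma=\tau^3,\qquad \lambda=\tau^5,\qquad \eta=\tau^9,\qquad \kappa=\tau^{10}.\]
The restriction on $\e$ gives
\begin{equation}\label{eqn:tau}
\tau\le K^{-20},
\end{equation}
which we use without further mention to absorb powers of $K$. A Gaussian vector or matrix has independent $\mathcal{N}(0,1)$ entries unless stated otherwise. Note that all $\ell$ entries of a Gaussian vector lie in $[-s,s]$ with probability at most $s^\ell$.

The first lemma provides coefficient vectors that stay fixed throughout the paper.

\begin{lemma}\label{lemma:b}
There exist $b_1,\ldots,b_K\in\re^m$ with $\|b_j\|\le K$ and with the following property. The matrix with rows $b_1,\ldots,b_m$, and every matrix whose rows are $q$ of the $b_j$ with distinct indices, has all its singular values at least $K^{-3}$.
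\end{lemma}
\begin{proof}
Let the $b_j$ be independent and Gaussian. By Markov's inequality, some norm exceeds $K$ with probability at most $m/K\le1/L$. The distance from $b_j$ to an independent subspace of codimension $\ell$ is at most $K^{-2}$ with probability at most $K^{-2\ell}$. Hence, outside an event of probability $mK^{-2}+K^qK^{-2(m-q)}$, each row of each of the matrices in question is at distance more than $K^{-2}$ from the span of the other rows. The sum of the inverse squares of these distances equals the sum of the inverse squares of the singular values. So the singular values are at least $K^{-2}/\sqrt m\ge K^{-3}$. The exceptional probabilities sum to less than $1$.
\end{proof}

For a matrix $Z$ with $n$ columns, let $\nu(Z)$ be the number of eigenvalues of $Z^TZ$ that do not exceed $\tau^2$.

\begin{lemma}\label{lemma:small}
Let $Z$ be a Gaussian $\ell\times n$ matrix with $\ell\ge1.6n$. Then, for $1\le s\le n$,
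\[\P\big(\nu(Z)\ge s,\ \|Z\|\le2K\big)\le\tau^{ns/2}.\]
\end{lemma}
\begin{proof}
By a volume comparison, the set of $n\times s$ matrices with orthonormal columns contains a $(\tau/K)$-net of itself, in the spectral norm, with at most $(3K/\tau)^{ns}$ elements. On the given event, some matrix $Y$ in this set has $\|ZY\|\le\tau$, so some element $Y_0$ of the net has $\|ZY_0\|\le3\tau$. For a fixed $Y_0$ the matrix $ZY_0$ is Gaussian, and this has probability at most $(3\tau)^{\ell s}$. The union bound gives $(18K\tau^{0.6})^{ns}\le\tau^{ns/2}$.
\end{proof}

\section{Masked Subgradients}\label{sec:mask}
This section involves no optimization. We consider a random matrix $A$ and a sequence of vectors that lie close to its row space. Each vector carries a small shift, which may depend on $A$ and on the past in any way.

\begin{assumption}\label{asum:mask}
The matrix $A\in\re^{m\times n}$ and the vectors $\beta_j\in\re^m$, $\zeta_j\in\re^n$ are independent and Gaussian, and
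\begin{equation}\label{eqn:u}
u_j=A^T(b_j+\sigma\beta_j)+\kappa\zeta_j+d_j\qquad\hbox{for }j=1,\ldots,K,
\end{equation}
where $d_j$ is a Borel function of $(A,u_1,\ldots,u_{j-1})$ with $\|d_j\|\le\lambda$.
\end{assumption}

We define the event
\[\G=\{\|A\|_F\le K,\ \hbox{and }\|\beta_j\|\le K,\ \|\zeta_j\|\le K\hbox{ for all }j\}.\]
Markov's inequality gives $\P(\G)\ge1-3/L>1/2$.

An observer who knows $A$ can recover the component of $d_j$ in the null space of $A$ almost exactly. Our aim is to show that an observer who sees only $q$ of the vectors $u_j$ cannot use the shifts to find null vectors. We will compare two independent copies of $A$, and the following lemma removes the shifts from that comparison. Here $\phi_C$ is the density of $\mathcal{N}(0,C)$ on $\re^n$, and $\varrho=\sigma K^8$.

\begin{lemma}\label{lemma:gauss}
Let $H\succeq0$ have at most $\nu$ eigenvalues not exceeding $\tau^2$, and let
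\[\Gamma=(1+n^{-2})\,\sigma^2(H+2\varrho I).\]
Suppose that $C\succeq\kappa^2I$ and $\|C-\sigma^2H\|\le2\sigma^2\varrho$. Then
\[\phi_C(z+d)\le e^{2/n}\kappa^{-\nu}\phi_\Gamma(z)\qquad\hbox{for all }z\in\re^n\hbox{ and }\|d\|\le2\lambda.\]
\end{lemma}
\begin{proof}
Let $\Gamma_0=\sigma^2(H+2\varrho I)$, so that $C\preceq\Gamma_0$. We apply the inequality $\|a+b\|^2\ge\|a\|^2/(1+n^{-2})-n^2\|b\|^2$ in the metric $\Gamma_0^{-1}$ and obtain
\[(z+d)^TC^{-1}(z+d)\ge z^T\Gamma^{-1}z-n^2\frac{4\lambda^2}{2\sigma^2\varrho}\ge z^T\Gamma^{-1}z-\frac1n.\]
It remains to compare the determinants. Let $h$ be the $i$-th eigenvalue of $H$. By Weyl's inequality, the $i$-th eigenvalue of $C$ is at least $\max\{\sigma^2(h-2\varrho),\kappa^2\}$. If $h>\tau^2$, then $\varrho/h\le K^{-12}$, and the ratio of the $i$-th eigenvalues of $\Gamma$ and $C$ is at most $1+2n^{-2}$. If $h\le\tau^2$, the eigenvalue of $\Gamma$ is at most $1$, and the ratio is at most $\kappa^{-2}$. Therefore $\det\Gamma/\det C\le e^{2/n}\kappa^{-2\nu}$, and the claim follows.
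\end{proof}

We can now state the masking result. Its proof is a second-moment computation of the type used for mixtures in hypothesis testing~\cite{IS}.

\begin{theorem}\label{thm:mask}
Let Assumption~\ref{asum:mask} hold. Fix a set $J\subset\{1,\ldots,K\}$ of size $q$, and let $U$ be the $q\times n$ matrix with rows $u_j$, $j\in J$. Let $1\le r\le n$, and let $\Phi$ be a Borel map from $\re^{q\times n}$ to the $r$-dimensional subspaces of $\re^n$. Then
\[\P\Big(\G\hbox{ holds and }\|Ay\|\le\tfrac{\tau}{2}\|y\|\hbox{ for all }y\in\Phi(U)\Big)\le3\tau^{nr/8}.\]
\end{theorem}
\begin{proof}
Let $B$ be the matrix with rows $b_j$, $j\in J$. Its pseudoinverse satisfies $\|B^+\|\le K^3$ by Lemma~\ref{lemma:b}. Let the rows of $O\in\re^{(m-q)\times m}$ be an orthonormal basis of the null space of $B$. We write
\[A=B^+F+O^TW,\qquad\hbox{where } F=BA\hbox{ and }W=OA.\]
The matrices $F$ and $W$ are independent, $W$ is Gaussian, and $F$ has a density $p_0(F)$ proportional to $\exp(-\frac12\|B^+F\|_F^2)$. We denote the rows of $F$ by $a_j=A^Tb_j$, $j\in J$.

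Let $\chi(A,U)$ be the indicator of the conditions
\[\|A\|_F\le K,\qquad \|U-F\|_F\le\sigma K^3,\qquad \|Ay\|\le\tfrac\tau2\|y\|\ \hbox{ for all }y\in\Phi(U).\]
The first two conditions hold on $\G$, by~\eqref{eqn:u}. It therefore suffices to bound $\pi=\E[\chi(A,U)]$. Let $p(U\mid A)$ be the conditional density of $U$ given $A$. Let $A'$ be an independent copy of $A$, with corresponding $F'$, $W'$ and $a_j'$. Since $\int p_0=1$, the Cauchy--Schwarz inequality yields
\begin{align}
\pi^2&\le\int\frac{\big(\E_A[\chi(A,U)\,p(U\mid A)]\big)^2}{p_0(U)}\,dU\notag\\
&=\E_{A,A'}\int\chi(A,U)\chi(A',U)\,\frac{p(U\mid A)\,p(U\mid A')}{p_0(U)}\,dU.\label{eqn:cs}
\end{align}

Suppose that $\chi(A,U)\chi(A',U)=1$. We have $\|B^+F'\|_F\le K$ and $\|B^+(U-F')\|_F\le\sigma K^6$, so that
\begin{equation}\label{eqn:p0}
p_0(U)\ge\tfrac12\,p_0(F').
\end{equation}
Let $Z$ be obtained by stacking $W$ and $W'$. It is a Gaussian matrix with $2(m-q)\ge1.6n$ rows. Since $\|Wy\|\le\|Ay\|$ and $\|W'y\|\le\|A'y\|$, we have $\|Zy\|\le\tau\|y\|$ on $\Phi(U)$. Thus, the pair $(A,A')$ satisfies
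\begin{equation}\label{eqn:pair}
\nu(Z)\ge r,\quad\|Z\|\le2K,\quad\|A\|_F\le K,\quad\|A'\|_F\le K,\quad\|F-F'\|_F\le2\sigma K^3.
\end{equation}

We next fix a pair satisfying~\eqref{eqn:pair} and estimate $\int p(U\mid A)p(U\mid A')\,dU$. Define
\[A''=B^+F+O^TW',\qquad H=A^TA+A''^TA''.\]
The matrix $H$ {\it does not depend on $F'$}. It satisfies $H\succeq Z^TZ$, so it has at most $\nu(Z)$ eigenvalues not exceeding $\tau^2$. Moreover, $\|A'-A''\|\le2\sigma K^6$, which gives $\|A'^TA'-A''^TA''\|\le\varrho$. Hence Lemma~\ref{lemma:gauss} applies to $H$ and to
\[C=C_A+C_{A'},\qquad\hbox{where }C_A=\sigma^2A^TA+\kappa^2I.\]

Given $A$ and $u_1,\ldots,u_{j-1}$, the vector $u_j$ has the law $\mathcal{N}(a_j+d_j,C_A)$. Consequently, given $A$ and only the earlier rows of $U$, its density is a mixture of the densities $\phi_{C_A}(\cdot-a_j-d)$ with $\|d\|\le\lambda$. The density $p(U\mid A)$ is the product of these mixtures over $j\in J$, and the same holds for $A'$. The integral over $u_j$ of the product of the two mixtures is an average of values $\phi_C(a_j-a_j'+d)$ with $\|d\|\le2\lambda$. By Lemma~\ref{lemma:gauss}, it is at most $e^{2/n}\kappa^{-\nu(Z)}\phi_\Gamma(a_j-a_j')$, whatever the earlier rows are. Integrating out the rows from the last to the first, we find
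\begin{equation}\label{eqn:overlap}
\int p(U\mid A)\,p(U\mid A')\,dU\le2\kappa^{-q\nu(Z)}\prod_{j\in J}\phi_\Gamma(a_j-a_j').
\end{equation}

We substitute~\eqref{eqn:p0} and~\eqref{eqn:overlap} in~\eqref{eqn:cs}, keep only the first two conditions of~\eqref{eqn:pair}, and take the expectation over $F'$ first. The density of $F'$ cancels the factor $1/p_0(F')$. Neither $\Gamma$ nor $Z$ depends on $F'$, so the product in~\eqref{eqn:overlap} integrates to $1$. Using Lemma~\ref{lemma:small} and $\kappa^{-q}\le\tau^{-n/4}$, we arrive at
\[\pi^2\le4\sum_{s=r}^n\kappa^{-qs}\,\P\big(\nu(Z)=s,\ \|Z\|\le2K\big)\le4\sum_{s\ge r}\tau^{ns/4}\le8\tau^{nr/4}.\]
\end{proof}

The shifts in Theorem~\ref{thm:mask} may encode complete null vectors of $A$, and the observer sees $U$ with infinite precision. Even so, finding $r$ independent null vectors has probability $\e^{\Omega(nr)}$, as it does without shifts. The reason is that the row spaces of two independent candidates for $A$ together cover all but a few directions, and a shift can be noticed only along those few.

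\section{Lower Bound on the Number of Queries}\label{sec:lower}
We now fix a method of the form~\eqref{eqn:method} and build an objective function while the method runs. The construction has $P$ phases with $N$ steps each, where
\[N=\lfloor n/25\rfloor,\qquad P=\left\lfloor\frac{L}{42\ln n}\right\rfloor+1.\]
For $p=0,\ldots,P-1$, we define
\[\rho_p=\tfrac12n^{-2p},\qquad\mu_p=\lambda n^{-2p},\qquad\delta_p=\frac{\rho_p}{n^2},\qquad D_p=\frac{\mu_p\rho_p}{\sqrt N},\]
and the levels $h_0=0$, $h_{p+1}=h_p-D_p/2$. Since $n^{-2p}\ge\tau$, we have
\begin{equation}\label{eqn:scales}
\delta_p\ge\tau^2,\qquad\mu_p\delta_p\ge2\tau^8,\qquad(4N+2)\mu_p\delta_p\le D_p/8.
\end{equation}

The function is the maximum of a growing list of {\it pieces}. Let $A$ be Gaussian, let $V$ be its null space, and generate $u_1,\ldots,u_m$ by~\eqref{eqn:u} with zero shifts. The list starts with the {\it fence} and the {\it tube},
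\[\tau^{-12}\big(\|x\|-\tfrac34\big)\qquad\hbox{and}\qquad\kappa^{-1}\big(\pm\la u_i,x\ra-\eta\big),\quad i=1,\ldots,m.\]
Let $\theta(x)=\max_{i\le m}|\la u_i,x\ra|$. We call a point $x$ {\it inner} if $\|x\|\le1$ and $\theta(x)\le2\eta$.

Phase $p$ has a center $c_p\in V$, with $c_0=0$, and it maintains a subspace $S$. It proceeds as follows.
\begin{enumerate}
\item At the start of the phase, set $S={\rm span}\{c_p\}$. Round the coordinates of $c_p$ to multiples of $\eta$, which gives $\tilde c_p$, and add the $2n$ pieces of the {\it wall}
\[h_p+\mu_p\big(\|x-\tilde c_p\|_\infty-2\rho_p\big).\]
Then create the first probe.
\item To create the $j$-th {\it probe}, choose a unit vector $v_{p,j}\in V$ orthogonal to $S$ and to $v_{p,1},\ldots,v_{p,j-1}$, by a fixed Borel rule. Generate the next vector of the sequence~\eqref{eqn:u} with the shift $\mu_pv_{p,j}$, and call it $u_{p,j}$. Add the piece
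\[h_p+\la u_{p,j},x\ra-4j\mu_p\delta_p.\]
\item A query $x$ is {\it exploratory} if it is inner and ${\rm dist}(x,S)>\delta_p$. When this happens, replace $S$ by ${\rm span}(S\cup\{x\})$ and create the next probe before answering.
\item Answer every query with $\tau^{12}$ times the value and the gradient of the largest piece at that point. Ties go to the earliest piece.
\item The phase ends when its $N$-th probe has been created and the current query has been answered. Then set $c_{p+1}=c_p-\rho_pN^{-1/2}\sum_{j=1}^Nv_{p,j}$.
\end{enumerate}
The choice in step 2 is possible because $\dim S\le N$ and $\dim V\ge n-m\ge2N$. No pieces are added after the last phase. If the method stops earlier, we complete the phases by creating the missing probes without further queries. We have $m+NP\le K$, and we give zero shifts to the unused vectors of~\eqref{eqn:u}. Each shift is then a Borel function of $A$ and the earlier vectors, so Assumption~\ref{asum:mask} holds. Let $\bar f$ be the maximum of all the pieces, and let $f=\tau^{12}\bar f$.

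The next lemma shows that the answers are consistent, and that the method makes no progress until the last phase is over.

\begin{lemma}\label{lemma:consistent}
On the event $\G$, the function $f$ satisfies Assumption~\ref{asum:f}, and the answers are the values $f(x_k)$ and subgradients $g(x_k)$ of $f$ for a fixed map $g$. Furthermore, every query $x$ made before the end of the last phase satisfies $f(x)-f^*>\e$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lemma:b}, the matrix with rows $b_i+\sigma\beta_i$, $i\le m$, has singular values at least $K^{-3}/2$. Also, $\kappa\|\zeta_j\|\le\eta/2$. From~\eqref{eqn:u} we obtain, for $\|x\|\le1$ and all $j$,
\begin{equation}\label{eqn:tube}
\|Ax\|\le K^4(\theta(x)+\eta),\qquad|\la u_j-d_j,x\ra|\le K^6(\theta(x)+\eta).
\end{equation}
In particular,
\begin{equation}\label{eqn:inner}
|\la u_{p,j},x\ra-\mu_p\la v_{p,j},x\ra|\le\tau^8\qquad\hbox{for every inner point }x.
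\end{equation}
Every affine piece has slope at most $\tau^{-11}$ and value at most $1$ at the origin. Hence $f$ is convex and $1$-Lipschitz.

We claim that every piece created after a query $x$ has been answered is, at $x$, strictly smaller than the piece that gave the answer. This proves consistency, with $g(x)$ the scaled gradient of the earliest largest piece. There are three cases.

If $\|x\|>1$, the fence is at least $\tau^{-12}\|x\|/4>1+\tau^{-11}\|x\|$, so it exceeds all other pieces. If $\|x\|\le1$ and $\theta(x)>2\eta$, the tube is at least $\theta(x)/(2\kappa)>1+2K^6\theta(x)$. By~\eqref{eqn:tube}, it then exceeds all walls and probes. In both cases $\bar f(x)>1$.

Now let $x$ be an inner query made in phase $p$, and let $j$ probes of this phase exist when it is answered. At that moment ${\rm dist}(x,S)\le\delta_p$, and $v_{p,i}$ is orthogonal to this $S$ for all $i\ge j$. By~\eqref{eqn:scales} and~\eqref{eqn:inner},
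\[|\la u_{p,i},x\ra|\le\tfrac32\mu_p\delta_p\qquad\hbox{for all }i\ge j.\]
Thus, the $j$-th probe is larger at $x$ than all later probes of the phase, and its value is at least $h_p-D_p/8$. In particular,
\begin{equation}\label{eqn:value}
\bar f(x)\ge h_p-D_p/8.
\end{equation}
Consider a piece of a later phase $p'$. The directions $v_{p',i}$ are orthogonal to $c_{p'}$, so the value of the piece at $x$ is at most $h_{p'}+\mu_{p'}\|x-c_{p'}\|+\tau^8$. With $R=\|x-\tilde c_p\|_\infty$, we have $\|x-c_{p'}\|\le\sqrt nR+3\rho_p$. The value is therefore at most
\[h_p-D_p/2+\tau^8+n^{-2}\mu_p(\sqrt nR+3\rho_p).\]
If $R\le4\rho_p$, this is at most $h_p-D_p/4$, which is below the $j$-th probe. If $R>4\rho_p$, it is less than $h_p+\mu_pR/2$, which is below the wall of phase $p$. This proves the claim.

Finally, we evaluate $\bar f$ at $c_P$. This point lies in $V$, it has norm at most $0.6$, and $\theta(c_P)\le\eta/2$. So it is inner, and the fence and the tube are at most $-1\le h_P$ there. For each $p<P$ we have $\|c_P-c_{p+1}\|\le2\delta_p$, whence
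\[\la v_{p,j},c_P\ra\le-\frac{\rho_p}{\sqrt N}+2\delta_p,\qquad\|c_P-\tilde c_p\|_\infty\le\tfrac54\rho_p.\]
By~\eqref{eqn:scales} and~\eqref{eqn:inner}, all pieces of phase $p$ are at most $h_p-\frac34D_p\le h_P$ at $c_P$. Therefore $\bar f(c_P)\le h_P<0$. Since $\bar f>1$ outside $X$, the minimum is attained in $X$. By~\eqref{eqn:value} and $h_P\le h_p-D_p/2$, every query made before the end of the last phase has $\bar f(x)-\bar f(c_P)\ge\tau^8$. This gives $f(x)-f^*\ge\tau^{20}>\e$.
\end{proof}

By Lemma~\ref{lemma:consistent}, an $\e$-accurate method has to make $N-1$ exploratory queries in every phase. We now use Theorem~\ref{thm:mask} to show that it cannot make them in quick succession. Let
\begin{equation}\label{eqn:r}
r=\left\lceil\frac{8M}{n\log_2(1/\tau)}\right\rceil+8.
\end{equation}

\begin{lemma}\label{lemma:window}
Let $T\le K^3$. With positive probability, $\G$ holds and no interval of at most $q$ consecutive queries contains $2r$ exploratory queries of one phase.
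\end{lemma}
\begin{proof}
We may assume that $2r\le N-1$. Suppose that $\G$ holds and that such an interval exists. Let $Y$ be the $n\times2r$ matrix whose columns are these exploratory queries. Each column has norm at most $1$, and it is at distance more than $\delta_p\ge\tau^2$ from the span of the earlier columns. So the singular values of $Y$ are at most $\sqrt n$, and their product is at least $\tau^{4r}$. It follows that the $r$-th largest singular value is at least $\tau^4/\sqrt n$. Let $\Sigma$ be the span of the $r$ leading left singular vectors, selected by a fixed Borel rule. By~\eqref{eqn:tube}, every unit vector $y\in\Sigma$ satisfies
\begin{equation}\label{eqn:null}
\|Ay\|\le\|AY\|\,\sqrt n\,\tau^{-4}\le3nK^4\eta\,\tau^{-4}\le\tau/2.
\end{equation}

We next show that $\Sigma$ can be recovered from $q$ of the vectors $u_j$ and a short description. The {\it label} of an answer records the type, the indices and the sign of the piece that was used. For a piece of a wall, it also records the relevant coordinate of $\tilde c_p$. The number of possible labels is at most
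\[1+2m+NP+2nP(2/\eta+1)\le\tau^{-10}.\]
An answer is determined by the query, the label and, for the tube or a probe, the vector $u_j$ named in the label. The {\it description} of the interval consists of its starting time, the state of the method at that time, a sequence of $q$ labels (padded if necessary), and the positions of the $2r$ exploratory queries. There are at most $(T+1)2^M\tau^{-10q}2^q$ descriptions.

Fix one description. Let $J$ be the set of indices of the vectors $u_j$ named in its labels, enlarged to size $q$ in a fixed way. Running~\eqref{eqn:method} from the given time and state, with the answers prescribed by the labels, produces the marked queries as Borel functions of $U=(u_j)_{j\in J}$. This defines a Borel map $\Phi$, which depends only on the method and the description. If the description is the correct one, then $\Phi(U)=\Sigma$, and~\eqref{eqn:null} holds on $\Phi(U)$.

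By Theorem~\ref{thm:mask} and the union bound, the probability that $\G$ holds and such an interval exists is at most
\[(T+1)\,2^M\,\tau^{-10q}\,2^q\cdot3\tau^{nr/8}\le6K^3\,2^q\,\tau^{3n/4}<\tfrac12.\]
Here we used $\tau^{nr/8}\le2^{-M}\tau^n$, which follows from~\eqref{eqn:r}. Since $\P(\G)>1/2$, the lemma is proved.
\end{proof}

The lower bound follows by combining the two lemmas.

\begin{theorem}\label{thm:main}
There are absolute constants $c>0$ and $n_0$ with the following property. If $n\ge n_0$ and $0<\e\le n^{-1000}$, then every $\e$-accurate deterministic method with $M$ bits and $T$ queries satisfies
\[TM\ge c\,\frac{n^3\ln^2(1/\e)}{\ln n}.\]
\end{theorem}
\begin{proof}
The claim is immediate if $T>K^3$. Otherwise, fix an outcome of the construction with the properties in Lemma~\ref{lemma:window}. By Lemma~\ref{lemma:consistent}, the run is a legitimate run of the method on a function satisfying Assumption~\ref{asum:f}. The output has error at most $\e$, so all $P$ phases must end within the first $T$ queries.

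Each phase contains $N-1$ exploratory queries. We split them into consecutive groups of size $2r$, leaving a remainder. By Lemma~\ref{lemma:window}, each group extends over more than $q$ queries. Thus, the number of queries in a phase is at least
\[\max\left\{N-1,\ q\left\lfloor\frac{N-1}{2r}\right\rfloor\right\}\ge c_1\frac{n^2}{r}\]
for an absolute constant $c_1>0$. (We use the second term if $2r\le N-1$, and the first term otherwise.) Since $M\ge n\ln(1/(2\e))\ge nL/2$, relation~\eqref{eqn:r} gives $r\le c_2M/(nL)$ with an absolute constant $c_2$. Finally, $P\ge L/(42\ln n)$, and therefore
\[T\ge\frac{L}{42\ln n}\cdot\frac{c_1n^3L}{c_2M}.\]
\end{proof}

Theorem~\ref{thm:main} has a simple reading in terms of the cutting-plane method, which uses $O(n^2L)$ bits and $O(nL)$ queries. A method that uses less memory by some factor must use more queries by the same factor, up to $O(\ln n)$. We record this together with the case of linear memory.

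\begin{corollary}\label{cor:main}
Let $n\ge n_0$ and $0<\e\le n^{-1000}$, and let $L=\ln(1/\e)$. The least value of $TM$ over all $\e$-accurate deterministic methods is $\Omega(n^3L^2/\ln n)$ and $O(n^3L^2)$. Moreover, an $\e$-accurate deterministic method with $M=O(nL)$ bits makes
\[T=\Omega\left(\frac{n^2L}{\ln n}\right)=\Omega(n^2)\]
queries.
\end{corollary}

The second statement covers every deterministic method that stores a constant number of vectors with $O(L)$ bits per coordinate. This includes the error-free method of~\cite{NL} at that precision, with any stepsizes, averaging weights or momentum terms. Up to the factor $\ln n$, no such method improves on the $O(n^2L)$ queries of the ellipsoid method. Changing the geometry does not help either, as the next result shows.

\begin{corollary}\label{cor:norm}
Let $X$ be the unit ball of an arbitrary norm $\|\cdot\|_X$ on $\re^n$, and let the Lipschitz condition in Assumption~\ref{asum:f} refer to this norm. Then the conclusion of Theorem~\ref{thm:main} holds for all $\e\le n^{-1001}$, with a smaller absolute constant $c$.
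\end{corollary}
\begin{proof}
By John's theorem, after a linear change of variables we have $\|x\|/\sqrt n\le\|x\|_X\le\|x\|$ for all $x$. If $f$ satisfies Assumption~\ref{asum:f} in the Euclidean setting, then $f/\sqrt n$ satisfies it for the norm $\|\cdot\|_X$. An $\e$-accurate method for this norm is therefore $\e\sqrt n$-accurate in the Euclidean setting, and Theorem~\ref{thm:main} applies.
\end{proof}

The hard functions are quite simple. Apart from the fence, they are maxima of $O(nL/\ln n)$ affine functions, which is $O(n)$ for polynomially small $\e$. The oracle is also a fixed map, so the bound holds even though the method may repeat a query and receive the same answer.

\section{Conclusion}\label{sec:con}
We have shown that deterministic subgradient methods with linear memory need a number of queries that is at least quadratic in the dimension. We have also shown that the cutting-plane method minimizes the product of memory and queries up to a factor $\ln n$. Both results come from masking the adaptive part of each subgradient with a random vector from the row space of a hidden matrix. The masking theorem places no restriction on how the adaptive part is chosen, so it can be combined with other resisting oracles.

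The results have three limitations. The construction adapts to the queries, and so it gives no bound for randomized methods. The exponent $1000$ in the accuracy requirement has not been optimized. Lastly, the bound is nearly tight for the product $TM$, but not for every memory size, as the results of~\cite{MNS} for large $M$ show. In particular, we do not determine the exact number of queries needed with linear memory.

\end{document}
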